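\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\mL{{\mathcal L}}
\def\mK{{\mathcal K}}
\def\mE{{\mathcal E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Schur multipliers and Lipschitz estimates below the trace class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<p<1$ and $r=p/(1-p)$. We prove that $\Phi$ is a Schur multiplier of the Schatten ideal $\mL_p$ if and only if
$$\Phi(x,y)=\sum_k t_ku_k(x)v_k(y),\qquad \sum_k|u_k|^2\le1,\quad \sum_k|v_k|^2\le1,\quad t\in\ell_r,$$
and that the multiplier norm is the least possible value of $\|t\|_r$. This extends Grothendieck's description of the multipliers of the trace class. We also show that the multipliers of the weak ideal $\mL_{p,\infty}$ are exactly the $p$-summable series of elementary tensors, and we describe explicitly the functions which satisfy a Lipschitz estimate in $\mL_{p,\infty}$.
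\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi$ be a bounded measurable function on the product of two standard probability spaces $(\Omega_1,m_1)$ and $(\Omega_2,m_2)$. A theorem going back to Grothendieck says that multiplication of integral kernels by $\Phi$ preserves the trace class $\mL_1$ if and only if
\begin{equation}\label{G1}
\Phi(x,y)=\sum_k u_k(x)v_k(y),\qquad \sum_k|u_k|^2\in L_\infty,\quad \sum_k|v_k|^2\in L_\infty.
\end{equation}
By Grothendieck's inequality, this is equivalent to a representation
\begin{equation}\label{G2}
\Phi(x,y)=\int u_s(x)v_s(y)\,d\nu(s),\qquad |u_s|,|v_s|\le1,
\end{equation}
with a finite measure $\nu$ (see \cite{Pe85,Pi12}). Atomic spaces give the case of matrices.

In perturbation theory such multipliers appear as the double operator integrals
$$T_\Phi(X)=\iint\Phi(x,y)\,dP_1(x)\,X\,dP_2(y)$$
of Birman and Solomyak \cite{BS}. Here $P_j$ is a spectral measure on a separable Hilbert space, absolutely continuous with respect to $m_j$. We call $\Phi$ a \emph{multiplier} of an ideal $\mE\subset\mL_2$ if $\|T_\Phi(X)\|_\mE\le C\|X\|_\mE$ for all such $P_1,P_2$, of any multiplicity. The best constant is denoted by $\|\Phi\|_{\mathfrak M(\mE)}$. The divided difference $f^{[1]}(x,y)=(f(x)-f(y))/(x-y)$ governs the estimate
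$$\|f(A)-f(B)\|_\mE\le C\|A-B\|_\mE.$$
A continuous function $f:\R\to\C$ is \emph{$\mE$-Lipschitz} if this holds for all bounded self-adjoint $A,B$ with $A-B\in\mE$.

Throughout the paper
$$0<p<1,\qquad r=\frac p{1-p}.$$
The problem of describing the multipliers of $\mL_p$ in this range was studied by Aleksandrov and Peller. In \cite{AP02} they solved it for Toeplitz matrices and for lacunary Hankel matrices. In \cite{AP20} they proved that these multipliers are completely bounded and gave sufficient conditions of tensor product type. As far as we know, the general problem has remained open.

Lipschitz estimates for $p<1$ were first considered by Peller \cite{Pe87}. For unitary operators he showed that $f\in B^{1/p}_{\infty,p}$ is sufficient and $f\in B^{1/p}_{p,p}$ is necessary. McDonald and Sukochev obtained the following result on the line.

\begin{thm}[\cite{MS}]\label{MSthm}
Every Lipschitz function in the homogeneous Besov class $\dot B^{1/p}_{r,p}(\R)$ is $\mL_p$-Lipschitz.
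\end{thm}

More recent work in the quasi-Banach range concerns divided differences of higher order \cite{CH}, Schur bounded patterns and Lipschitz estimates in general ideals \cite{MSZ}, and Arazy's conjecture \cite{HS}.

Our first result solves the multiplier problem for $\mL_p$, with equality of norms.

\begin{thm}\label{M1}
A function $\Phi\in L_\infty(m_1\times m_2)$ is a multiplier of $\mL_p$ if and only if
\begin{equation}\label{rep}
\Phi=\sum_{k\ge0}t_k\,u_k\otimes v_k,\qquad \sum_k|u_k|^2\le1,\quad\sum_k|v_k|^2\le1
\end{equation}
almost everywhere, with measurable $u_k,v_k$ and $t\in\ell_r$. The quantity $\|\Phi\|_{\mathfrak M(\mL_p)}$ is the minimum of $\|t\|_r$ over all such representations.
\end{thm}

This is the analogue of \eqref{G1}. The analogue of \eqref{G2} turns out to describe a different class, namely the multipliers of the weak ideal.

\begin{thm}\label{M2}
A function $\Phi\in L_\infty(m_1\times m_2)$ is a multiplier of $\mL_{p,\infty}$ if and only if
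\begin{equation}\label{rep2}
\Phi=\sum_{k\ge0}c_k\,u_k\otimes v_k,\qquad \|u_k\|_\infty\le1,\quad\|v_k\|_\infty\le1,\quad c\in\ell_p.
\end{equation}
The infimum of $\|c\|_p$ is equivalent to $\|\Phi\|_{\mathfrak M(\mL_{p,\infty})}$, with constants depending only on $p$.
\end{thm}

For divided differences this criterion can be made explicit. Fix an integer $N>1/p$ and put $d=2N$. For a differentiable function $f$ with bounded derivative let
$$W_f(z)=|\operatorname{Im}z|^{d}\int_\R\frac{f'(t)\,dt}{(t-z)^{d+1}},\qquad z\in\C\setminus\R.$$
Cut the strips $2^j\le|\operatorname{Im}z|<2^{j+1}$, $j\in\mathbb Z$, into dyadic squares $Q$ of side $2^{j-3}$. Let $(\beta_n(f))_{n\ge0}$ be the decreasing rearrangement of the numbers $b_Q=\sup_Q|W_f|$. Let $E_n(f')$ be the error of best uniform approximation of $f'$ by piecewise polynomials of degree less than $d$ with at most $n$ free knots. The pieces need not match, and values at the knots are ignored.

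\begin{thm}\label{M3}
1. A function $f$ is $\mL_{p,\infty}$-Lipschitz if and only if it is differentiable, $f'$ is bounded, and
\begin{equation}\label{cond}
\sum_{n\ge0}\Big(\frac{\beta_n(f)+E_n(f')}{n+1}\Big)^p<\infty.
\end{equation}
For $p<1/2$ the term $E_n(f')$ may be omitted.

2. Every such function is $\mL_p$-Lipschitz. Conversely, every $\mL_p$-Lipschitz function is differentiable and satisfies
\begin{equation}\label{cond2}
\sum_{n\ge0}\big(\beta_n(f)+E_n(f')\big)^r<\infty.
\end{equation}
\end{thm}

\begin{rem}
One step in the proof of Theorem~\ref{M2} parallels the construction of operator integrals by Potapov, Sukochev, Usachev and Zanin \cite{PSUZ}, which builds on ideas of Turpin and Waelbroeck \cite{TW} and of Kalton. There the missing Bochner integral is replaced by a dyadic sequence of integral sums $S_j$, and smoothness of the integrand makes the differences $S_j-S_{j-1}$ $p$-summable. We use a similar dyadic sequence without smoothness, taking the sums from an extremal problem. Theorem~\ref{M2} shows that every bounded double operator integral on $\mL_{p,\infty}$ arises in this way.
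\end{rem}

\begin{rem}
The sufficiency parts of Theorems~\ref{M1} and~\ref{M2} are of the kind given in \cite{AP20}, and we claim no novelty for them. What is new is necessity. The two classes are distinct. The diagonal matrix with entries $n^{-1/r}(\log n)^{-1/p}$, $n\ge2$, has the form \eqref{rep}, but it violates \eqref{lower} below, as one sees from vectors which are constant on the first $n$ coordinates.
\end{rem}

\begin{rem}
The condition $\beta(f)\in\ell_r$ is one of the usual descriptions of $\dot B^{1/p}_{r,r}$. So, among Lipschitz functions, the $\mL_p$-Lipschitz ones lie between $\dot B^{1/p}_{r,p}$ and $\dot B^{1/p}_{r,r}$. For $\mL_p$ our explicit conditions \eqref{cond} and \eqref{cond2} still differ in the second Lorentz index. The exact criterion there is Theorem~\ref{M1} combined with Lemma~\ref{loewner}. We do not describe the multipliers of $\mL_{1,\infty}$.
\end{rem}

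\section{Preliminaries}

Let $\mu(k,X)$, $k\ge0$, be the singular values of $X$, and let $n(s,X)$ be the number of those exceeding $s$. The same notation is used for sequences. We put
$$\|X\|_p^p=\sum_k\mu(k,X)^p,\qquad \|X\|_{p,\infty}^p=\sup_{s>0}s^pn(s,X).$$
Each $\mu(k,\cdot)$ is lower semicontinuous in the weak operator topology. The map $T_\Phi$ has norm at most $\|\Phi\|_\infty$ on $\mL_2$. We have $T_{u\otimes v}(X)=uXv$, where $u$ and $v$ stand for $\int u\,dP_1$ and $\int v\,dP_2$. An \emph{elementary tensor} is a function $u\otimes v$ with $u,v$ bounded and measurable.

A nonincreasing sequence $x\ge0$ belongs to $\ell_{r,q}$ if the equivalent quantities
\begin{equation}\label{lor}
\sum_{n\ge0}(n+1)^{q/r-1}x_n^q\asymp\sum_{j\in\mathbb Z}2^{jq}\,n(2^j,x)^{q/r}
\end{equation}
are finite. Thus \eqref{cond} is membership in $\ell_{r,p}$, and \eqref{cond2} is membership in $\ell_{r,r}$. For such $x$, Hardy's inequalities give
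\begin{equation}\label{hardy}
\Big(\frac1n\sum_{k<n}x_k^{1/d}\Big)^d\in\ell_{r,q}\quad(\text{since }rd>1),\qquad
\frac1n\sum_{k\ge n}x_k\in\ell_{r,q}\quad(\text{if }r<1).
\end{equation}

\begin{dfn}
Let $\mK(\Phi)$ be the set of operators $L_2(m_2)\to L_2(m_1)$ with kernels $\xi(x)\Phi(x,y)\eta(y)$, where $\|\xi\|_2,\|\eta\|_2\le1$. Put
$$\sigma_n(\Phi)=\sup_{K\in\mK(\Phi)}\mu(n,K),\qquad e_n(\Phi)=\sup_{K\in\mK(\Phi)}\sum_{k\ge n}\mu(k,K).$$
For finite matrices we use the same definitions with counting measures.
\end{dfn}

The elements of $\mK(\Phi)$ are images of rank one contractions under $T_\Phi$. The sum $\sum_{k\ge n}\mu(k,K)$ is the distance in $\mL_1$ from $K$ to the operators of rank at most $n$. The functional $e_0$ is subadditive and weak$^*$ lower semicontinuous on $L_\infty(m_1\times m_2)$.

We call a representation \eqref{rep} \emph{ordered} if $t_0\ge t_1\ge\dots\ge0$. For an ordered representation the Cauchy--Schwarz inequality gives
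\begin{equation}\label{tail}
e_n(\Phi)\le e_0\Big(\sum_{k\ge n}t_ku_k\otimes v_k\Big)\le t_n.
\end{equation}

\begin{lem}\label{aver}
Let $\phi_i\in L_1(m_1)$ and $\psi_j\in L_1(m_2)$ be finitely many functions of norm at most $1$, and let $M_{ij}=\iint\phi_i\Phi\psi_j\,dm_1dm_2$. For every $K'\in\mK(M)$ there is $K\in\mK(\Phi)$ with $\mu(k,K')\le\mu(k,K)$ for all $k$.
\end{lem}

\begin{proof}
Let $K'=(\alpha_iM_{ij}\alpha'_j)$. Put
$$\xi=\Big(\sum_i|\alpha_i|^2|\phi_i|\Big)^{1/2},\qquad (Ug)_i=\alpha_i\int_{\xi>0}\frac{\phi_ig}{\xi}\,dm_1.$$
Then $\|\xi\|_2\le1$, and $\|Ug\|^2\le\sum_i|\alpha_i|^2\int_{\xi>0}|\phi_i||g|^2\xi^{-2}\,dm_1\le\|g\|_2^2$. Define $\eta$ and $U'$ in the same way from $\alpha'_j$ and $\psi_j$. If $K$ has kernel $\xi\Phi\eta$, then $K'=UK(U')^{\mathrm t}$.
\end{proof}

Fix increasing sequences of finite partitions of $\Omega_1$ and $\Omega_2$ which generate the $\sigma$-algebras. Let $M_l$ be the matrix of averages of $\Phi$ over the rectangles of positive measure in the $l$-th partition. Lemma~\ref{aver} applies to $M_l$. The corresponding step functions $\Phi_l$ tend to $\Phi$ weak$^*$. In particular, $\|\Phi\|_\infty\le e_0(\Phi)$.

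\begin{lem}\label{limit}
Suppose that each $M_l$ has an ordered representation with coefficients $t^l_k$, and that $\sup_lt^l_0<\infty$. Then, along a subsequence, $t^l_k\to t_k$ for all $k$, and there are measurable $u_k,v_k$ with $\sum|u_k|^2\le1$, $\sum|v_k|^2\le1$ and
$$e_0\Big(\Phi-\sum_{k<n}t_ku_k\otimes v_k\Big)\le t_n,\qquad n\ge0.$$
\end{lem}

\begin{proof}
Write $\Phi_l=\sum_kt_k^lu_k^l\otimes v_k^l$. Choose a subsequence along which all $t_k^l$ converge and all $u_k^l,v_k^l$ converge weak$^*$. The conditions $\sum_{k<n}|u_k|^2\le1$ and $\sum_{k<n}|v_k|^2\le1$ are weak$^*$ closed. Testing on products of integrable functions shows that $u_k^l\otimes v_k^l\to u_k\otimes v_k$ weak$^*$. It remains to use \eqref{tail} and the semicontinuity of $e_0$.
\end{proof}

Both multiplier theorems rest on the following statement about finite matrices.

\begin{thm}\label{key}
Let $F$ be continuous and concave on $[0,\infty)$ and smooth on $(0,\infty)$, with $F(0)=0$ and $F'>0$. Let $M$ be a finite matrix of rank $\kappa$ and let $\varepsilon>0$. There is $K\in\mK(M)$, with nonzero singular values $s_0\ge\dots\ge s_{\kappa-1}$, such that $M$ has an ordered representation with
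$$t_k=\frac{\Theta+\varepsilon}{F'(s_k)}\quad(k<\kappa),\qquad t_k=0\quad(k\ge\kappa),\qquad \Theta=\sum_{k<\kappa}s_kF'(s_k).$$
\end{thm}

We first deduce Theorem~\ref{M1} from it.

\begin{proof}[Proof of Theorem~\ref{M1}]
Clearly $\sup_{K\in\mK(\Phi)}\|K\|_p\le\|\Phi\|_{\mathfrak M(\mL_p)}$. Suppose that this supremum is $1$. Apply Theorem~\ref{key} to $M_l$ with $F(s)=s^p/p$ and $\varepsilon=1/l$. By Lemma~\ref{aver}, $\Theta=\sum s_k^p\le1$. Hence
$$t_k^l=(\Theta+1/l)s_k^{1-p},\qquad \|t^l\|_r=(\Theta+1/l)\Theta^{1/r}\le1+1/l.$$
Lemma~\ref{limit} gives a sequence $t$ with $\|t\|_r\le1$. Since $t_n\to0$, the representation \eqref{rep} holds, with convergence in $L_\infty$.

Conversely, assume \eqref{rep} with $t\in\ell_r$, so that $T_\Phi(X)=\sum t_ku_kXv_k$. Write $X=YZ$ with $\|Y\|_{2p}^2=\|Z\|_{2p}^2=\|X\|_p$. The reverse Minkowski inequality $\sum\|A_k\|_p\le\|\sum A_k\|_p$, valid for $A_k\ge0$ and $p\le1$, gives
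$$\sum_k\|u_kY\|_{2p}^2=\sum_k\big\|Y^*|u_k|^2Y\big\|_p\le\|X\|_p.$$
The same bound holds for $\sum\|Zv_k\|_{2p}^2$. Thus $\sum\|u_kXv_k\|_p\le\|X\|_p$. By the $p$-triangle inequality and H\"older's inequality,
$$\|T_\Phi(X)\|_p^p\le\sum_k|t_k|^p\|u_kXv_k\|_p^p\le\|t\|_r^p\|X\|_p^p.$$
We have shown that
\begin{equation}\label{equal}
\|\Phi\|_{\mathfrak M(\mL_p)}=\sup_{K\in\mK(\Phi)}\|K\|_p=\min\|t\|_r.
\end{equation}
In particular, the multiplicities of $P_1,P_2$ play no role for $\mL_p$.
\end{proof}

Theorem~\ref{key} is proved in Section~\ref{sec:key}. Theorem~\ref{M2}, proved in Section~\ref{sec:weak}, presents two further difficulties. The best finite rank approximation of $K\in\mK(\Phi)$ depends on $K$, whereas the dyadic sums must serve all $K$ at once. Also, the difference of two consecutive sums has to be split into few elementary tensors of small uniform norm. We resolve the first difficulty by Theorem~\ref{key} with a logarithmic $F$, and the second by Kashin's theorem, which is recalled in the appendix. Section~\ref{sec:lip} contains the proof of Theorem~\ref{M3}.

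From now on $C$ denotes positive constants which depend only on $p$ and $N$.

\section{Proof of Theorem~\ref{key}}\label{sec:key}

We choose the weights by maximising a spectral functional, as in Lewis's change of density \cite{Le}.

\begin{proof}[Proof of Theorem~\ref{key}]
Let $M$ have $m$ rows and $m'$ columns. For unit vectors $\xi,\eta$ with strictly positive entries put $K=(\xi_iM_{ij}\eta_j)$ and
$$J(\xi,\eta)=\Tr F(|K|)+\frac\varepsilon m\sum_i\log\xi_i+\frac\varepsilon{m'}\sum_j\log\eta_j.$$
The first term is continuous and bounded, so $J\to-\infty$ when some entry tends to $0$. Hence $J$ attains its maximum. At a maximum point write the singular value decomposition as $K_{ij}=\sum_{k<\kappa}s_kU_{ik}V_{jk}$, where $U$ and $V$ have orthonormal columns.

The rank of $K$ equals $\kappa$ for all positive $\xi,\eta$. So, near the maximum point, the nonzero singular values stay in a compact subset of $(0,\infty)$. There $\Tr F(|K|)=\Tr G(K^*K)$, where $G$ is smooth, $G(0)=0$, and $G(s^2)=F(s)$ near that subset.

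Let $\pi_i$ be the $i$-th coordinate projection. Then $\xi_i\partial_{\xi_i}(K^*K)=2K^*\pi_iK$. The first order trace formula $\frac d{dt}\Tr G(H_t)=\Tr(G'(H_t)\dot H_t)$ gives
$$\xi_i\partial_{\xi_i}\Tr F(|K|)=2\Tr\big(G'(K^*K)K^*\pi_iK\big)=\sum_{k<\kappa}s_kF'(s_k)|U_{ik}|^2.$$
By the Lagrange multiplier rule there is $\Lambda$ such that
$$\sum_{k<\kappa}s_kF'(s_k)|U_{ik}|^2+\frac\varepsilon m=\Lambda\xi_i^2\qquad\text{for all }i.$$
Summing over $i$ we find $\Lambda=\Theta+\varepsilon$. The same argument applies to $\eta$ and $V$, with the same $\Lambda$. Put
$$u_k(i)=\Big(\frac{s_kF'(s_k)}\Lambda\Big)^{1/2}\frac{U_{ik}}{\xi_i},\qquad
v_k(j)=\Big(\frac{s_kF'(s_k)}\Lambda\Big)^{1/2}\frac{V_{jk}}{\eta_j}.$$
Then $\sum_k|u_k(i)|^2\le1$, $\sum_k|v_k(j)|^2\le1$, and
$$M_{ij}=\frac{K_{ij}}{\xi_i\eta_j}=\sum_{k<\kappa}\frac\Lambda{F'(s_k)}u_k(i)v_k(j).$$
This representation is ordered because $F$ is concave.
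\end{proof}

\section{The result for the weak ideal}\label{sec:weak}

The first lemma supplies the substitute for integral sums.

\begin{lem}\label{sums}
If $n\ge1$ and $e_n(\Phi)<\infty$, then there is a sum $S$ of $2n$ elementary tensors with $e_0(\Phi-S)\le4e_n(\Phi)$.
\end{lem}

\begin{proof}
Write $e=e_n(\Phi)$. Apply Theorem~\ref{key} to $M_l$ with
$$\lambda=e/n+1/l,\qquad F(s)=\log(1+s/\lambda),\qquad \varepsilon=n-e/\lambda>0.$$
Put $s_k=0$ beyond the rank. By Lemma~\ref{aver}, $\sum_{k\ge n}s_k\le e$. Hence
$$\Theta=\sum_k\frac{s_k}{s_k+\lambda}\le n+\frac e\lambda,\qquad t_k^l\le2n(s_k+\lambda).$$
Since $s_0\le\|\Phi\|_\infty$ and $s_{2n}\le e/n$, the numbers $t_0^l$ are bounded and $t^l_{2n}\le4e+2n/l$. Now apply Lemma~\ref{limit}.
\end{proof}

\begin{lem}\label{flat}
If $\Delta$ is a sum of $n$ elementary tensors, then it is also a sum of $3n$ elementary tensors, each of uniform norm at most $Ce_0(\Delta)/n$.
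\end{lem}

\begin{proof}
The matrices of averages of $\Delta$ have rank at most $n$. Theorem~\ref{key} with $F(s)=s$ and $\varepsilon=1/l$ gives $t_0^l\le e_0(\Delta)+1/l$ and $t_n^l=0$. By Lemma~\ref{limit},
$$\Delta(x,y)=e_0(\Delta)\sum_{k<n}u_k(x)v_k(y),$$
where $u(x)$ and $v(y)$ lie in the unit ball of $\C^n$. Compose $u$ and $v$ with the maps of Lemma~\ref{kashin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{M2}]
1. \emph{Sufficiency.} We have $\Tr\min(|X|,s)=\int_0^sn(t,X)\,dt$, and so
$$\|X\|_{p,\infty}^p\le\sup_{s>0}s^{p-1}\Tr\min(|X|,s)\le\frac1{1-p}\|X\|_{p,\infty}^p.$$
By Rotfel'd's inequality \cite{Ro}, $X\mapsto\Tr F(|X|)$ is subadditive for nondecreasing concave $F$ with $F(0)=0$. Hence the middle expression is subadditive, and \eqref{rep2} gives
$$\|T_\Phi(X)\|_{p,\infty}^p\le(1-p)^{-1}\|c\|_p^p\|X\|_{p,\infty}^p.$$

2. \emph{A lower bound.} Write $\sigma_k=\sigma_k(\Phi)$. We claim that
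\begin{equation}\label{lower}
\sum_k\sigma_k^p\le\|\Phi\|^p_{\mathfrak M(\mL_{p,\infty})}.
\end{equation}
Fix $n$, $s>0$ and an integer $m>(\sigma_0/s)^p$. For $1\le j\le m$ choose $K_j\in\mK(\Phi)$ with
$$n(sj^{1/p},K_j)\ge\#\{k\le n:\sigma_k>sj^{1/p}\}.$$
Let $X_j$ be a contraction of rank at most one with $T_\Phi(X_j)=K_j$. Take the direct sum of $m$ copies of the spectral measures and put $X=\bigoplus_jj^{-1/p}X_j$. Then $\|X\|_{p,\infty}\le1$ and $T_\Phi(X)=\bigoplus_jj^{-1/p}K_j$. Therefore
$$s^pn(s,T_\Phi(X))\ge s^p\sum_{k\le n}\#\{j\ge1:j<(\sigma_k/s)^p\}\ge\sum_{k\le n}(\sigma_k^p-s^p).$$
Letting $s\to0$ and then $n\to\infty$ proves \eqref{lower}.

3. \emph{The dyadic sums.} Suppose that $\sigma\in\ell_p$, and write $e_n=e_n(\Phi)$. We have $e_0\le\|\sigma\|_p$ and $e_{2^j}\le\sum_{i\ge j}2^i\sigma_{2^i}$. As $p<1$, it follows that
\begin{equation}\label{esum}
e_0^p+\sum_{j\ge0}2^{j(1-p)}e_{2^j}^p\le\|\sigma\|_p^p+\sum_{i\ge0}2^{ip}\sigma_{2^i}^p\sum_{0\le j\le i}2^{j(1-p)}\le C\|\sigma\|_p^p.
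\end{equation}
Let $S_j$ be given by Lemma~\ref{sums} with $n=2^j$, and let $S_{-1}=0$. Then $\|\Phi-S_j\|_\infty\le4e_{2^j}\to0$, so that
$$\Phi=\sum_{j\ge0}(S_j-S_{j-1}).$$
The $j$-th difference is a sum of $3\cdot2^j$ elementary tensors, and $e_0(S_j-S_{j-1})\le8e_{\lfloor2^{j-1}\rfloor}$. By Lemma~\ref{flat} it is a sum of $9\cdot2^j$ elementary tensors of uniform norm at most $C2^{-j}e_{\lfloor2^{j-1}\rfloor}$. Collecting these terms, we obtain \eqref{rep2} with
$$\|c\|_p^p\le C\sum_{j\ge0}2^{j(1-p)}e_{\lfloor2^{j-1}\rfloor}^p\le C\|\sigma\|_p^p.$$
The three steps together give
\begin{equation}\label{equiv}
\|\Phi\|_{\mathfrak M(\mL_{p,\infty})}\asymp\|\sigma(\Phi)\|_p\asymp\inf\|c\|_p,
\end{equation}
which proves the theorem.
\end{proof}

\section{The case of divided differences}\label{sec:lip}

For differentiable $f$ we put $f^{[1]}(x,x)=f'(x)$. The following reduction is standard; compare \cite{MS} and \cite[Theorem A.1]{MSZ}.

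\begin{lem}\label{loewner}
Let $\mE$ be $\mL_p$ or $\mL_{p,\infty}$. A function $f$ is $\mE$-Lipschitz if and only if it is differentiable and the matrices $(f^{[1]}(x,y))_{x,y\in S}$, with $S\subset\R$ finite, are uniformly bounded in $\mathfrak M(\mE)$. In this case $f'$ is bounded.
\end{lem}

\begin{proof}
Let $f$ be $\mE$-Lipschitz. Since $\mE\subset\mL_1$, we have $\|f(A+X)-f(A)\|_1\le\mathrm{const}\,\|X\|_1$ for self-adjoint $X$ of rank one. Adding rank one perturbations one at a time extends this to all self-adjoint $X\in\mL_1$. Such a function is operator Lipschitz, and hence differentiable by the theorem of Johnson and Williams (see \cite{AP16} for both facts).

For Hermitian matrices $A$ and $X$, the derivative of $f(A+tX)$ at $0$ is $T_{f^{[1]}}(X)$. Taking $A$ block diagonal and $X$ block off-diagonal, we bound $T_{f^{[1]}}$ for any two spectral measures on $S$ of finite multiplicity. Infinite multiplicity follows by compression and semicontinuity.

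Conversely, $f(A)-f(B)=T_{f^{[1]}}(A-B)$ for matrices. For bounded operators, apply this to finite-dimensional compressions converging strongly, and use semicontinuity again.
\end{proof}

For the rest of the section $f$ and $g$ are differentiable and have bounded derivatives. Let $\sigma_n(f)$ and $e_n(f)$ be the suprema of $\sigma_n$ and $e_n$ over the matrices in Lemma~\ref{loewner}. These quantities increase with $S$. Therefore \eqref{tail}, \eqref{equal}, \eqref{esum} and \eqref{equiv} give the following.
\begin{itemize}
\item[(A)] $f$ is $\mL_{p,\infty}$-Lipschitz if and only if $\sigma(f)\in\ell_p$. In that case $f$ is $\mL_p$-Lipschitz and $e(f)\in\ell_{r,p}$.
\item[(B)] If $f$ is $\mL_p$-Lipschitz, then $e(f)\in\ell_r$.
\end{itemize}
Lower bounds for $e_n(f)$ will come from almost diagonal matrices, as in Semmes's treatment of Hankel operators \cite{Se}.

\begin{lem}\label{test}
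Let $\phi_1,\dots,\phi_n$ be complex measures on $\R$ of total variation at most $4$, either all finitely supported or all absolutely continuous. Put $M_{ij}=\iint f^{[1]}\,d\phi_i\,d\phi_j$. If
$$|M_{ii}|\ge\Lambda\quad\text{for all }i,\qquad \sum_{i\ne j}|M_{ij}|^2\le n\Lambda^2/16,$$
then $e_{\lfloor n/2\rfloor}(f)\ge\Lambda/64$.
\end{lem}

\begin{proof}
The diagonal of $M$ is at $\mL_1$-distance at least $n\Lambda/2$ from the matrices of rank at most $n/2$. The off-diagonal part has trace norm at most $n\Lambda/4$. Hence $\sum_{k\ge\lfloor n/2\rfloor}\mu(k,M)\ge n\Lambda/4$.

For finitely supported measures this sum is at most $16n\,e_{\lfloor n/2\rfloor}(f)$, by Lemma~\ref{aver}. The same bound holds for absolutely continuous measures by discretisation and dominated convergence, since $f^{[1]}$ is bounded and continuous off the diagonal.
\end{proof}

\begin{lem}\label{beta}
Let $q=p$ or $q=r$. If $e(f)\in\ell_{r,q}$, then $\beta(f)\in\ell_{r,q}$.
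\end{lem}

\begin{proof}
We treat the upper half-plane. For the lower one, replace $f$ by $\bar f$. Write $y_z=\operatorname{Im}z$ and $W_f(z)=y_z^{2N}G(z)$, so that $G$ is holomorphic. Let $\rho$ be the hyperbolic distance. Hyperbolic balls of radius $t$ have area at most $Ce^t$, and the squares $Q$ have hyperbolic area and diameter comparable to $1$.

1. The measures $d\phi_z=y_z^N(t-z)^{-N-1}dt$ have total variation at most $\pi$. For $a,b$ in the upper half-plane, the residue theorem gives
$$\int_\R(u-a)^{-N-1}(t-u-b)^{-N-1}du=2\pi i\tbinom{2N}N(t-a-b)^{-2N-1}.$$
Since $f^{[1]}(s,t)=\int_0^1f'(\theta s+(1-\theta)t)\,d\theta$, the function $M(z,w)=\iint f^{[1]}d\phi_zd\phi_w$ equals
$$2\pi i\tbinom{2N}Ny_z^Ny_w^N\int_0^1\theta^N(1-\theta)^NG(\theta z+(1-\theta)w)\,d\theta.$$
Thus $M(z,z)=\frac{2\pi i}{2N+1}W_f(z)$, and for $z\ne w$
\begin{equation}\label{path}
M(z,w)=\frac{2\pi i\binom{2N}Ny_z^Ny_w^N}{(z-w)^{2N+1}}\int_w^z(\zeta-w)^N(z-\zeta)^NG(\zeta)\,d\zeta.
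\end{equation}

2. As $N>1/p=1+1/r$, we can fix $\gamma$ with $1/r<\gamma<N-1$. The function $W_f$ is bounded. Put
$$W^*(z)=\sup_w|W_f(w)|e^{-\gamma\rho(z,w)}.$$
Call $w$ a \emph{peak of level $j$} if $2^j<|W_f(w)|\le2^{j+1}$ and $W^*(w)\le2|W_f(w)|$.

Let $z,w$ be peaks of level $j$ with $\rho(z,w)\ge2$, and let $D=|z-\bar w|$. Then $|z-w|\ge D/2$ and $y_zy_w/D^2\le e^{-\rho(z,w)}$. In \eqref{path} integrate vertically from $w$ to height $D$, then horizontally, and then vertically down to $z$. On this path $|\zeta-z|,|\zeta-w|\le2D$.

At height $h$ above $z$ we have $|\zeta-z|\le h$ and $|G(\zeta)|\le2^{j+2}(h/y_z)^\gamma h^{-2N}$. So this segment contributes at most $C2^jD^Ny_z^{1-N}$ to the integral. Likewise the segment above $w$ contributes at most $C2^jD^Ny_w^{1-N}$. The horizontal segment contributes at most $C2^jD(D/y_z)^\gamma\le C2^jD^Ny_z^{1-N}$. Hence
$$|M(z,w)|\le C2^j\,y_zy_w/D^2\le C2^je^{-\rho(z,w)}.$$

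3. If points $z_i$ have mutual distances at least $R\ge2$, then $\sum_{k\ne i}e^{-2\rho(z_i,z_k)}\le Ce^{-R}$. Fix $R$ so large that Lemma~\ref{test}, with $\Lambda=2\pi2^j/(2N+1)$, applies to every finite $R$-separated family of peaks of level $j$. Such a family has at most $2n(2^j/C,e(f))$ elements. So that many balls of radius $R$ cover all peaks of level $j$.

Suppose that $|W_f(z)|>2^{j+1}$. Choose $w$ with $2|W_f(w)|e^{-\gamma\rho(z,w)}\ge W^*(z)$. Then $W^*(w)\le e^{\gamma\rho(z,w)}W^*(z)\le2|W_f(w)|$. Thus $w$ is a peak of some level $j+i$ with $i\ge0$, and $e^{\gamma\rho(z,w)}\le2^{i+1}$. Counting squares, we obtain
$$n(2^{j+1},\beta(f))\le C\sum_{i\ge0}2^{i/\gamma}\,n(2^{j+i}/C,e(f)).$$
Raise this to the power $q/r\le1$, multiply by $2^{jq}$ and sum over $j$. Since $\gamma r>1$, the assertion follows from \eqref{lor}.
\end{proof}

Next we remove the large values of $W_f$ by subtracting a rational function. The expansion used for this is of Coifman--Rochberg type \cite{CR}. We measure the remainder by the Zygmund seminorm
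$$\|g\|_Z=\sup_{x\in\R,\ u>0}\frac{|g(x+u)+g(x-u)-2g(x)|}u.$$
Let $V_n(g')$ be the infimum of those $\delta$ for which one can remove at most $n$ points from $\R$ so that $\osc_Ig'\le\delta$ on each remaining open interval $I$. Clearly $E_n\le V_n$.

\begin{lem}\label{rat}
Let $q=p$ or $q=r$, and let $\beta(f)\in\ell_{r,q}$. There are a nonincreasing sequence $\varepsilon\in\ell_{r,q}$ and decompositions $f=R_n+g_n$, $n\ge1$, where $R_n$ is a bounded rational function, the kernel $R_n^{[1]}$ has rank at most $dn$, and
$$\|g_n\|_Z+E_n(R_n')\le C\varepsilon_n.$$
If $p<1/2$, then $V_n(g_n')$ is also dominated by a nonincreasing sequence in $\ell_{r,q}$.
\end{lem}

\begin{proof}
1. Put $y_z=|\operatorname{Im}z|$ and $h_z(t)=y_z/(t-\bar z)$. We write $h_Q$ and $y_Q$ when $z$ is the centre $z_Q$ of $Q$. For $l\ge0$ let $A_{Q,l}=2^{-l}h_Q^{d+1+l}$, and let $A_{Q,l}^{(-1)}$ be its primitive vanishing at infinity. Since $|h_Q|\le1$,
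\begin{equation}\label{atom}
|A_{Q,l}^{(j)}|\le C(2/3)^l\,y_Q^{-j}|h_Q|^{d+1+j},\qquad -1\le j\le d.
\end{equation}
Let $\psi=u^{-1}(\chi_{(x,x+u)}-\chi_{(x-u,x)})$, so that $\|g\|_Z$ is the supremum of $|\int g'\psi|$ over $x$ and $u$. Using \eqref{atom} with $j=1$ for $u\le y_Q$ and with $j=-1$ for $u>y_Q$, we get
$$\Big|\int A_{Q,l}\psi\Big|\le C(2/3)^l\min\Big(\frac u{y_Q},\frac{y_Q}u\Big)\sum_{t\in\{x,x\pm u\}}|h_Q(t)|^2.$$
The sum of $|h_Q(t)|^2$ over the squares of one strip is at most $C$. Hence
\begin{equation}\label{abs}
\sum_{Q,l}\Big|\int A_{Q,l}\psi\Big|\le C.
\end{equation}

For $z\in Q$ we have $|z-z_Q|\le y_Q/8$. The binomial series therefore gives $h_z^{d+1}=\sum_la_l(z)A_{Q,l}$ with $|a_l(z)|\le C2^{-l}$. Calder\'on's reproducing formula reads
$$\int f'\psi=c_d\int_{\C\setminus\R}W_f(z)\Big(\int h_z^{d+1}\psi\Big)\frac{d\operatorname{area}(z)}{y_z^2}.$$
For $f'\in L_2$ it follows from Plancherel's theorem. For bounded $f'$ it follows by truncation and dominated convergence, using \eqref{abs}. Integrating over each square, we obtain numbers $\theta_{Q,l}$, independent of $\psi$, such that
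\begin{equation}\label{expand}
\int f'\psi=\sum_{Q,l}\theta_{Q,l}\int A_{Q,l}\psi,\qquad|\theta_{Q,l}|\le C2^{-l}b_Q.
\end{equation}

2. List the nonzero numbers $2^{-l}b_Q$ as $\lambda_0\ge\lambda_1\ge\dots$, and index the corresponding $\theta_{Q,l}$ and $A_{Q,l}$ in the same way. (If there are none, $f$ is affine and we take $R_n=0$.) Since $n(s,\lambda)=\sum_ln(2^ls,\beta(f))$, we have $\lambda\in\ell_{r,q}$ by \eqref{lor}. Put
$$R_n=\sum_{k<n}\theta_kA_k^{(-1)},\qquad \varepsilon_n=\Big(\frac1n\sum_{k<n}\lambda_k^{1/d}\Big)^d.$$
Then $\varepsilon\in\ell_{r,q}$ by \eqref{hardy}. By \eqref{abs} and \eqref{expand}, $\|g_n\|_Z\le C\lambda_n\le C\varepsilon_n$.

For each $Q$, the indices $l$ occurring in $R_n$ form an initial segment. So $R_n=P/S$ with $\deg P<\deg S\le dn$. The function $S(x)S(y)R_n^{[1]}(x,y)$ is a polynomial of degree less than $dn$ in $x$. This gives the bound on the rank.

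3. Consider one function $A=A_{Q,l}$ and an interval $I$. Put $\omega(I)=y_Q^{-1}\int_I|h_Q|^2$ and $\delta=\dist(z_Q,I)$. Then $\omega(\R)=\pi$ and $\omega(I)\ge y_Q\min(|I|,\delta)/(4\delta^2)$.

On $I$ the function $A$ is within $C\omega(I)^d$ of a polynomial of degree less than $d$. This follows from \eqref{atom}, taking a Taylor polynomial if $|I|\le\delta$ and zero otherwise.

Let $\omega_k$ be the measure attached to $A_k$. Cut $\R$ into $n$ intervals of equal mass for $\sum_{k<n}\lambda_k^{1/d}\omega_k$. On each of them $R_n'$ is approximated with error at most
$$C\sum_{k<n}\lambda_k\omega_k(I)^d\le C\Big(\sum_{k<n}\lambda_k^{1/d}\omega_k(I)\Big)^d\le C\varepsilon_n.$$

4. If $p<1/2$, then $r<1$ and $\lambda\in\ell_1$. By \eqref{expand}, $g_n'$ differs by a constant from $\sum_{k\ge n}\theta_kA_k$. By \eqref{atom} its total variation is at most $C\sum_{k\ge n}\lambda_k$. So $V_n(g_n')\le\frac Cn\sum_{k\ge n}\lambda_k$, and \eqref{hardy} applies.
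\end{proof}

For functions with small Zygmund seminorm, only the oscillation of the derivative matters. The proof of the second assertion below adapts the partition argument of Nazarov and Peller \cite{NP}.

\begin{lem}\label{zyg}
If $\|g\|_Z\le\varepsilon$ and $n\ge1$, then

1. $V_n(g')\le C(\varepsilon+E_n(g'))$;

2. $\sigma_{15n}(g)\le C(\varepsilon+V_n(g'))/n$;

3. $V_{12n}(g')\le C(\varepsilon+e_n(g))$.
\end{lem}

\begin{proof}
Write $L=g^{[1]}$. We begin with two estimates.

On a bounded interval $J$, the function $g$ differs from its linear interpolant by at most $\varepsilon|J|/2$. To see this, take the second difference centred at a point of maximal deviation and reaching the nearer endpoint. So the slopes of $g$ over $J$ and over a subinterval of at least half its length differ by at most $2\varepsilon$. By iteration, the slopes over $J$ and over any $J'\subset J$ differ by at most $C\varepsilon(1+\log(|J|/|J'|))$.

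If $y<x<x'$ and $\theta=(x'-x)/(x'-y)\le1/2$, it follows that
$$|L(x',y)-L(x,y)|=\theta|L(x,x')-L(x,y)|\le C\varepsilon\theta^{3/4}.$$
The case of $y$ on the right is symmetric. Thus
\begin{equation}\label{far}
\osc_IL(\cdot,y)\le C\varepsilon\Big(\frac{|I|}{\dist(y,I)}\Big)^{3/4}\qquad\text{if }\dist(y,I)\ge|I|.
\end{equation}

In a family of disjoint intervals, the $k$-th interval of length at least $|I|$ on either side of $I$ is at distance at least $(k-1)|I|$ from it. Hence
\begin{equation}\label{pack}
\sum_{J:\,|J|\ge|I|}\min\Big(1,\frac{|I|}{\dist(I,J)}\Big)^{3/2}\le C.
\end{equation}

1. Let $|g'-P|\le\delta$ on $I$, with $\deg P<d$. If $I$ is unbounded, then $P$ is constant. If $I$ is bounded, the Zygmund seminorm on $I$ of a primitive of $P$ is at most $\varepsilon+2\delta$. This seminorm and $\osc_IP$ are norms on the finite-dimensional space of such polynomials modulo constants. Both are invariant under rescaling of $I$. Hence $\osc_IP\le C(\varepsilon+\delta)$, which proves the assertion.

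2. Let $\delta>V_n(g')$, and let $\xi,\eta$ be finitely supported unit vectors indexed by $\R$. Remove at most $3n$ points so that every remaining open interval $I$ satisfies
$$\osc_Ig'\le\delta,\qquad\sum_{x\in I}(|\xi_x|^2+|\eta_x|^2)\le1/n.$$
These intervals and points form at most $7n$ cells.

If $\dist(y,I)<|I|$, then $\osc_IL(\cdot,y)\le\delta+2\varepsilon$. This is clear for $y\in\bar I$. Otherwise let $a$ be the endpoint of $I$ nearest to $y$. Then $L(x,y)$ is a convex combination of $L(x,a)$ and $L(a,y)$, and $|L(a,y)-L(a,2a-y)|\le\varepsilon$ with $2a-y\in I$. So $L(x,y)$ lies within $\varepsilon$ of the closed convex hull of $g'(I)$.

Choose a point $x_I$ in each cell, and for $x\in I$, $y\in J$ put
$$L_0(x,y)=L(x,y)-L(x_I,y)-L(x,x_J)+L(x_I,x_J).$$
The kernel $L-L_0$ has rank at most $14n$. The kernel $L_0$ is symmetric and vanishes if one of the cells is a point. For open cells with $|I|\le|J|$, the preceding paragraph and \eqref{far} give
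$$|L_0|\le C(\varepsilon+\delta)\min\big(1,|I|/\dist(I,J)\big)^{3/4}\qquad\text{on }I\times J.$$
By \eqref{pack}, the matrix $K_0=(\xi_xL_0(x,y)\eta_y)$ satisfies $\|K_0\|_2^2\le C(\varepsilon+\delta)^2/n$. Hence $\mu(n,K_0)\le C(\varepsilon+\delta)/n$, and the assertion follows.

3. Let $\Lambda>C_1(\varepsilon+e_n(g))$, where $C_1\ge64$ is large. Call $[x,x']$ \emph{bad} if $|g'(x)-g'(x')|>4\Lambda$. Put
$$D(x,z)=g'(x)+g'(z)-2L(x,z)=\iint L\,d(\delta_x-\delta_z)\,d(\delta_x-\delta_z).$$
If $z$ is the midpoint of a bad interval, then $|D(x,z)-D(x',z)|\ge4\Lambda-2\varepsilon$. So $|D|\ge\Lambda$ for one of the two halves.

Suppose there are $k$ disjoint bad intervals, and take such a half of each. Select the shortest half, discard the others at distance less than its length from it (there are at most two), and repeat. We are left with $k'\ge k/3$ intervals satisfying $\dist(I,J)\ge\min(|I|,|J|)$.

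Let $\phi_I$ be the difference of the unit masses at the endpoints of $I$. By \eqref{far} and \eqref{pack}, the squares of the moduli of the off-diagonal entries in Lemma~\ref{test} sum to at most $Ck'\varepsilon^2\le k'\Lambda^2/16$. That lemma gives $e_{\lfloor k'/2\rfloor}(g)\ge\Lambda/64>e_n(g)$. Hence $k'<2n$ and $k<6n$.

Finally put $a_0=-\infty$ and, as long as $a_i<+\infty$,
$$a_{i+1}=\sup\{b>a_i:\osc_{(a_i,b)}g'\le4\Lambda\}.$$
This set is nonempty, since otherwise there would be infinitely many disjoint bad intervals. If $a_{i+1}$ is finite, then $(a_i,a_{i+2})$ contains a bad interval. So fewer than $12n$ of the points $a_i$ are finite, and $V_{12n}(g')\le4\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{M3}]
Assume \eqref{cond}, and take the decomposition of Lemma~\ref{rat} with $q=p$. Then $E_{2n}(g_n')\le E_n(f')+C\varepsilon_n$. Parts 1 and 2 of Lemma~\ref{zyg} give
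$$\sigma_{(d+30)n}(f)\le\sigma_{30n}(g_n)\le C\,\frac{\varepsilon_n+E_n(f')}n.$$
Also $\sigma_0(f)\le\|f'\|_\infty$. Therefore $\sigma(f)\in\ell_p$. By (A), $f$ is both $\mL_{p,\infty}$-Lipschitz and $\mL_p$-Lipschitz. If $p<1/2$, we reach the same conclusion from $\beta(f)\in\ell_{r,p}$ alone, by inserting the last assertion of Lemma~\ref{rat} into part 2 of Lemma~\ref{zyg}.

Conversely, let $f$ be $\mL_{p,\infty}$-Lipschitz and $q=p$, or let $f$ be $\mL_p$-Lipschitz and $q=r$. By Lemma~\ref{loewner}, $f$ is differentiable with bounded derivative. By (A) and (B), $e(f)\in\ell_{r,q}$. Lemma~\ref{beta} gives $\beta(f)\in\ell_{r,q}$, so Lemma~\ref{rat} applies.

Since $R_n^{[1]}$ has rank at most $dn$, we have $e_{(d+1)n}(g_n)\le e_n(f)$. Part 3 of Lemma~\ref{zyg} now yields
$$E_{(12d+13)n}(f')\le V_{12(d+1)n}(g_n')+E_n(R_n')\le C(\varepsilon_n+e_n(f)).$$
Thus $(E_n(f'))\in\ell_{r,q}$. This proves \eqref{cond} in the first case and \eqref{cond2} in the second.
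\end{proof}

\section{Appendix (Kashin decompositions)}

We use Kashin's theorem \cite{Ka} in the following form (see \cite[Chapter 6]{Pi89}). There is an absolute constant $c>0$ such that, for every $n$, a uniformly distributed $2n$-dimensional subspace $G\subset\R^{3n}$ satisfies
\begin{equation}\label{ka}
\|x\|_1\ge c\sqrt n\,\|x\|_2,\qquad x\in G,
\end{equation}
with probability greater than $1/2$. The idea of deducing Grothendieck's inequality from such subspaces is due to Krivine (see \cite{Pi12}). We repeat the argument because we need the number of terms.

\begin{lem}\label{kashin}
For every $n$ there are Borel maps $a,b$ from the unit ball of $\C^n$ to $\C^{3n}$ such that
$$\sum_{k=1}^{3n}a_k(u)b_k(v)=\sum_{k=1}^nu_kv_k,\qquad\|a(u)\|_\infty,\ \|b(v)\|_\infty\le\frac2{c\sqrt n}.$$
\end{lem}

\begin{proof}
A random rotation gives an orthogonal decomposition $\R^{3n}=G_0\oplus G_1\oplus G_2$ into $n$-dimensional subspaces for which both $G_0\oplus G_1$ and $G_0\oplus G_2$ satisfy \eqref{ka}. Identify $\R^n$ with $G_0$.

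Let $u$ be in the unit ball of $G_0$. The functional $\langle u,\cdot\rangle$ has norm at most $1/(c\sqrt n)$ on $(G_0\oplus G_2,\|\cdot\|_1)$. By the Hahn--Banach theorem there is $a(u)\in u+G_1$ with $\|a(u)\|_\infty\le1/(c\sqrt n)$. Choosing the one of least Euclidean norm makes $a$ a Borel map. In the same way we find $b(v)\in v+G_2$. By orthogonality, $\langle a(u),b(v)\rangle=\langle u,v\rangle$. For complex vectors, apply these maps to the real and imaginary parts separately.
\end{proof}

\end{document}
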